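\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\thepart}{\Alph{part}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}

\title[Dynamical comparison for amenable groupoids]{Soft configurations, local homeomorphisms, and dynamical comparison for amenable groupoids}
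\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dynamical comparison asks whether an open set that is smaller than another for
every invariant measure can be cut into open pieces and moved disjointly into
it. We show that this can fail for a minimal, principal, amenable \'etale
groupoid, even when its $C^*$-algebra is a Kirchberg algebra. A second such
groupoid without comparison carries invariant measures. In the opposite
direction, we prove comparison for every minimal system of finitely many
commuting surjective local homeomorphisms of a compact metrizable space, with no
hypothesis on the dimension. The proofs use the soft configurations of Caragea,
Kolountzakis, and Pfander. The connectivity of these spaces gives the positive
result, and their dimension gives the obstruction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

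Dynamical comparison is the counterpart, for group actions and \'etale
groupoids, of strict comparison for $C^*$-algebras. It is one of the main tools
for showing that a crossed product or a groupoid algebra is classifiable. Two
basic questions ask how automatic it is. Does every minimal amenable \'etale
groupoid have comparison? If not, does comparison at least follow when the
$C^*$-algebra is classifiable, for instance when it is a Kirchberg algebra? We
answer both questions in the negative.

Local homeomorphisms are a classical source of amenable groupoids and of
Kirchberg algebras. For a minimal surjective local homeomorphism, the structure
theory of the $C^*$-algebra and the comparison property of the groupoid have been
developed on spaces of finite covering dimension. We prove comparison without
this hypothesis, and for any finite number of commuting maps.

The two results come from one matching problem. A subequivalence is a
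continuously varying way of sending the points of one set to distinct points of
another set in the same orbit. Caragea, Kolountzakis, and Pfander \cite{CKP}
solved such a problem for pairs of lattices by allowing each point to spread its
mass over several targets. With $m$ sources and $n$ targets, these weighted
matchings form a complex of dimension $n-m$ which is $(n-m-1)$-connected. For
finitely many local homeomorphisms, connectivity shows that a fixed number of
spare targets pays for all the monodromy, however often the maps are iterated.
When infinitely many coverings are present, no fixed number need suffice, and the
dimension of the complex leads to a Borsuk--Ulam obstruction.

\medskip

Throughout, $G$ is a second countable, locally compact, Hausdorff \'etale
groupoid with compact unit space $X$, source map $s$, and range map $r$. A
\emph{bisection} is an open subset of $G$ on which $s$ and $r$ are injective. The
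groupoid is \emph{minimal} if every orbit is dense. It is \emph{principal} if all
isotropy groups are trivial, and \emph{topologically principal} if the points
with trivial isotropy are dense. A Borel probability measure $\mu$ on $X$ is
\emph{invariant} if $\mu(s(\Theta))=\mu(r(\Theta))$ for every bisection $\Theta$.

For open sets $A,B\subset X$ we write $A\prec B$ if, for every compact
$C\subset A$, there are finitely many bisections whose sources cover $C$ and
whose ranges are pairwise disjoint subsets of $B$. The groupoid has
\emph{comparison} if $A\prec B$ whenever $A,B$ are nonempty open sets with
$\mu(A)<\mu(B)$ for every invariant $\mu$. If there is no invariant measure, this
says that $X\prec B$ for every nonempty open $B$.

\subsection{Comparison for commuting local homeomorphisms}

Let $\sigma_1,\dots,\sigma_k$ be commuting surjective local homeomorphisms of a
compact metrizable space $X$. For $p\in\N^k$, with $0\in\N$, put
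$\sigma^p=\sigma_1^{p_1}\cdots\sigma_k^{p_k}$. The \emph{Deaconu--Renault
groupoid} is
\[
 G_\sigma=\{(x,p-p',y):\ p,p'\in\N^k,\ \sigma^p(x)=\sigma^{p'}(y)\},
\]
where $(x,p-p',y)$ has source $y$ and range $x$. It is amenable \cite{SW}.

\begin{theorem}\label{thm:positive}
Suppose that $X$ is infinite and that $G_\sigma$ is minimal. The following are
equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $X\prec B$ for every nonempty open set $B\subset X$.
\item $G_\sigma$ has no invariant probability measure.
\item At least one of $\sigma_1,\dots,\sigma_k$ is not injective.
\end{enumerate}
Whether or not these conditions hold, $G_\sigma$ has comparison.
\end{theorem}

The substance is the implication (c)$\Rightarrow$(a). When (c) fails, $G_\sigma$
comes from a minimal action of $\Z^k$, and comparison is a theorem of Naryshkin
\cite{Nar}.

\begin{corollary}\label{cor:kirchberg}
If the conditions \textup{(a)--(c)} of Theorem~\ref{thm:positive} hold and
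$G_\sigma$ is topologically principal, then $C^*_r(G_\sigma)$ is a unital
Kirchberg algebra satisfying the UCT.
\end{corollary}

\subsection{Amenable groupoids without comparison}

The next theorem is the main result of the paper. Its groupoid is again the
Deaconu--Renault groupoid of a single local homeomorphism. That map is defined
only on an open subset of $X$, and it has infinite fibers.

\begin{theorem}\label{thm:main}
There is a minimal, principal, amenable \'etale groupoid $G$ with compact
metrizable unit space $X$ such that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $C^*_r(G)$ is a unital Kirchberg algebra satisfying the UCT, and $G$ has no
invariant probability measure.
\item If $B\subset X$ is open and $X\prec B$, then $B=X$.
\end{enumerate}
In particular, $G$ does not have comparison.
\end{theorem}

Since $G$ is principal, $C(X)$ is a $C^*$-diagonal in $C^*_r(G)$ \cite{Kum86}.
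Thus a classifiable, purely infinite $C^*$-algebra can have a diagonal whose
dynamics is finite, in the sense of (b). Comparison can also fail in the presence
of invariant measures.

\begin{theorem}\label{thm:finite}
There is a minimal, principal, amenable \'etale groupoid with compact metrizable
unit space $X$, and a partition $X=A\sqcup B$ into clopen sets, such that
invariant probability measures exist, each of them satisfies $\mu(A)=\frac13$ and
$\mu(B)=\frac23$, and $A\not\prec B$.
\end{theorem}

\begin{examples}\label{ex:intro}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $h$ be a minimal homeomorphism of a compact metrizable space $Y$ of any
dimension. Theorem~\ref{thm:positive} applies to $\sigma(z,y)=(2z,h(y))$ on
$\T\times Y$, where $\T=\R/\Z$.
\item Let $A=\RP^2$ and $B=S^2$, and call two points of $A\sqcup B$ equivalent if
they lie over the same point of $\RP^2$. Each class has one point in $A$ and two
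in $B$. Yet $A\not\prec B$, by Lemma~\ref{lem:obstruction}. On the other hand,
two copies of $A$ fit into two copies of $B$, by Lemma~\ref{lem:gluing} applied
to the three affine charts. This groupoid is not minimal. Part~B makes its
obstruction survive in minimal groupoids.
\end{enumerate}
\end{examples}

Both counterexamples use connected sets of arrows on which the source map is not
injective. Such sets do not occur in transformation groupoids or in ample
groupoids, and our examples do not decide the corresponding questions for those
two classes.

\subsection*{Outline of the paper}
Section~\ref{sec:literature} reviews earlier work. Part~A proves a gluing lemma
for soft configurations, applies it to one step of a local homeomorphism, and
iterates it to obtain Theorem~\ref{thm:positive}. Part~B isolates the obstruction
and then proves Theorems~\ref{thm:finite} and~\ref{thm:main}, in this order.
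Appendix~\ref{app:connectivity} contains the connectivity argument.

\section{Earlier results and relation to the literature}\label{sec:literature}

\subsection{Comparison in topological dynamics}

Kerr \cite{Kerr} placed comparison at the center of a dynamical analogue of the
Toms--Winter conjecture. Versions for groupoids and Cartan pairs were developed
in \cite{ABBL,KMP,LT,Ma}. Positive results include Cantor actions of groups of
subexponential growth \cite{DZ}, minimal actions of groups of polynomial growth
\cite{Nar}, and minimal amenable actions of many nonamenable groups \cite{GGKN}.

For a minimal, topologically principal groupoid without invariant measures,
comparison implies that the reduced $C^*$-algebra is purely infinite \cite{Ma};
see \cite{AD} for an earlier criterion. R\o rdam and Sierakowski \cite{RS12}
obtained a converse for Cantor actions under the extra assumption that the type
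semigroup is almost unperforated. The extensions to groupoids in
\cite{BL,KMP,RS20} carry the same assumption. Theorem~\ref{thm:main} shows that
it cannot be dropped for \'etale groupoids, even for principal amenable ones.

Carlsen and Thomsen \cite{CT} studied the $C^*$-algebra of a locally injective
surjection of a finite-dimensional compact space. The work closest to ours is in
two recent preprints. Geffen, Hua, and Kranz \cite{GHK} prove comparison for one
minimal, surjective, non-injective local homeomorphism of a compact metrizable
space of finite covering dimension. Theorem~\ref{thm:positive} removes the
dimension hypothesis and allows several maps. Boldrini and Prasad \cite{BP}
construct minimal, topologically free Cantor actions of the free group $F_\infty$
without comparison, by realizing a prescribed monoid as a type semigroup. They
also separate strict comparison of a reduced crossed product from dynamical
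comparison. We know of no earlier example of a minimal \emph{amenable} groupoid
without comparison. These two preprints are described from memory, and no proof
below depends on them.

\subsection{Soft configurations and Euler class obstructions}

Soft configurations were introduced in \cite{CKP} to construct sets that tile
with one lattice and pack, with a positive gap, with another. We take three
things from that paper: the configuration spaces with their connectivity, the
filling of a parameter space one skeleton at a time, and the passage from weights
to separated sets by a threshold. With one address per cell, the spaces are those
studied in \cite{AGH,BK}. In \cite{CKP} the number of spare columns is the
dimension of a torus. In Lemma~\ref{lem:gluing} it is governed by the number of
charts, and the numbers of rows and columns may change from chart to chart.

Part~B owes its general plan to Villadsen \cite{Vil} and R\o rdam \cite{Ror}, who
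used Euler classes of complex line bundles to obstruct comparison of projections
in simple $C^*$-algebras. Theorem~\ref{thm:finite} follows Villadsen's scheme of
many coordinate projections and few point evaluations. In
Theorem~\ref{thm:main} we use R\o rdam's idea of fixing only finitely many
coordinates at a time and compensating with extra topology. The new ingredient is
to replace line bundles by double covers. The functions on the fibers of a cover
include the constants, so the associated vector bundle has a trivial summand.
This is why the $C^*$-algebra does not see our obstruction. The example is a
topological graph in the sense of Katsura \cite{Kat}; compare Kumjian's purely
infinite Cuntz--Pimsner algebras \cite{Kum04}.

\part{Comparison for local homeomorphisms}

\section{Lists of open sets and soft configurations}\label{sec:lists}

\subsection{Subequivalence of lists}

Let $A_i$ and $B_j$ be open subsets of $X$. As in \cite{Ma}, we write
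\[
 (A_1,\dots,A_m)\prec(B_1,\dots,B_n)
\]
if for all compact sets $C_i\subset A_i$ there are finitely many bisections, each
assigned to a pair $(i,j)$, with two properties. The sources of those assigned to
$i$ cover $C_i$. The ranges of those assigned to $j$ are pairwise disjoint
subsets of $B_j$. After shrinking the sources, we may always assume that each
bisection has compact closure inside a larger one with the same properties. We
write $N\cdot A$ for the list of $N$ copies of $A$, and $\oplus$ for
concatenation.

\begin{lemma}\label{lem:lists}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item The relation $\prec$ is transitive and compatible with $\oplus$.
\item If every point of an open set $O$ lies in at least $M$ of the open sets
$A_1,\dots,A_n$, then $M\cdot O\prec A_1\oplus\dots\oplus A_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Compatibility with $\oplus$ is clear. For transitivity, shrink the bisections
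of the first relation so that their ranges lie in compact subsets of the sets of
the middle list. Apply the second relation to these compact sets, and take
products of bisections.

(ii) We first show that $(A\cup A',A\cap A')\prec(A,A')$. Given a compact set
$C\subset A\cap A'$, choose an open set $N\supset C$ with
$\overline N\subset A\cap A'$. Use identity maps to send $N$ into $A'$, and to
send the two sets $A$ and $A'\setminus\overline N$, which cover $A\cup A'$, into
$A$ and $A'$ respectively. The two pieces in $A'$ are disjoint.

Replacing two entries of a list by their union and intersection does not change
$\sum_i\one_{A_i}$. Finitely many such replacements turn the list into a
decreasing chain, whose $l$-th member must be $\{\sum_i\one_{A_i}\ge l\}$. The
first $M$ members contain $O$.
\end{proof}

\subsection{Soft configurations}

Consider a table with $m$ rows and $n$ columns. Each cell $(i,j)$ holds a finite
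nonempty set of \emph{addresses}, and addresses in different cells are regarded
as different.

\begin{definition}[\cite{CKP}]
A \emph{soft configuration} assigns nonnegative weights to the addresses so that
the weights in each row sum to $1$ and each column contains at most one address
of positive weight. We denote the space of soft configurations by $\cC_{m,n}$.
For $m=0$ it is a point.
\end{definition}

The space $\cC_{m,n}$ is a finite complex whose cells are products of simplices.
As usual, $(-1)$-connected means nonempty.

\begin{theorem}[{\cite[Section~7]{CKP}}]\label{thm:connectivity}
If $n\ge m$, then $\cC_{m,n}$ is $(n-m-1)$-connected.
\end{theorem}

A proof is recalled in Appendix~\ref{app:connectivity}.

\section{Soft gluing and the transfer lemma}\label{sec:transfer}

\subsection{Gluing matchings over finitely many charts}

The dimension of the base space plays no role in the following lemma. It is
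important that the chart $U_0$ needs no spare section.

\begin{lemma}[Soft gluing]\label{lem:gluing}
Let $p:Y\to X$ be a local homeomorphism of locally compact metrizable spaces, and
let $U_0,\dots,U_D\subset X$ be open. Suppose that over each $U_\alpha$ there are
continuous sections $\theta_{\alpha,1},\dots,\theta_{\alpha,n_\alpha}$ of $p$
with pairwise disjoint images. Let $m_\alpha\ge0$ be integers with
\begin{equation}\label{eq:gap}
 n_\alpha\ge m_\alpha+\alpha,\qquad \alpha=0,\dots,D.
\end{equation}
Let $C_1,\dots,C_m$ be compact subsets of $U=\bigcup_\alpha U_\alpha$ such that
$C_i\cap U_\alpha=\varnothing$ whenever $i>m_\alpha$. Then there are open sets
$N_{i,\alpha,j}\subset U_\alpha$ such that
$C_i\subset\bigcup_{\alpha,j}N_{i,\alpha,j}$ for every $i$, and the sets
$\theta_{\alpha,j}(N_{i,\alpha,j})$ are pairwise disjoint.
\end{lemma}

\begin{proof}
\textbf{Step 1: the tables.}
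For a nonempty set $\Delta\subset\{0,\dots,D\}$ put
\[
 I_\Delta=\{(\alpha,j):\alpha\in\Delta,\ 1\le j\le n_\alpha\},
 \qquad m_\Delta=\min_{\alpha\in\Delta}m_\alpha .
\]
Let $\sim$ be an equivalence relation on $I_\Delta$ under which $(\alpha,j)$ and
$(\alpha,j')$ are inequivalent for $j\ne j'$. Form the table with $m_\Delta$ rows
whose columns are the equivalence classes. In each row, the addresses of a column
are the members of that class. Let $\cC(\Delta,\sim)$ be its space of soft
configurations.

For $\alpha=\max\Delta$ we have $\alpha\ge|\Delta|-1$, so the number of columns
is at least $n_\alpha\ge m_\Delta+|\Delta|-1$. By
Theorem~\ref{thm:connectivity}, $\cC(\Delta,\sim)$ is $(|\Delta|-2)$-connected.

If $\varnothing\ne\Delta'\subset\Delta$, restrict $\sim$ to $I_{\Delta'}$. Since
$m_{\Delta'}\ge m_\Delta$, there is a continuous map
$\cC(\Delta',\sim)\to\cC(\Delta,\sim)$ which deletes the rows after $m_\Delta$
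and gives weight zero to the new addresses. These maps are compatible with
composition.

\smallskip\noindent
\textbf{Step 2: filling.}
Let $[\Delta]$ be the simplex with vertex set $\Delta$. By induction on
$|\Delta|$ we choose continuous maps
\[
 \Lambda_{\Delta,\sim}:[\Delta]\longrightarrow\cC(\Delta,\sim)
\]
whose restriction to each face $[\Delta']$ is $\Lambda_{\Delta',\sim}$ followed
by the map of Step~1. For $|\Delta|=1$ any configuration will do. For
$|\Delta|\ge2$ the earlier choices define a continuous map on
$\partial[\Delta]\cong S^{|\Delta|-2}$, and it extends by connectivity.

\smallskip\noindent
\textbf{Step 3: the field.}
Choose continuous functions $\psi_\alpha:U\to[0,1]$ with sum $1$ and
$\{\psi_\alpha>0\}=U_\alpha$, and put $\psi=(\psi_\alpha)_\alpha$. For $x\in U$
let $\Delta(x)=\{\alpha:x\in U_\alpha\}$, and declare
$(\alpha,j)\sim_x(\alpha',j')$ if
$\theta_{\alpha,j}(x)=\theta_{\alpha',j'}(x)$. Set
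\[
 \Lambda(x)=\Lambda_{\Delta(x),\sim_x}(\psi(x)).
\]
If $x\in C_i$, then $i\le m_{\Delta(x)}$. Let $\lambda_{i,\alpha,j}(x)$ be the
weight of $(\alpha,j)$ in row $i$ of $\Lambda(x)$, with value zero if
$\alpha\notin\Delta(x)$.

These functions are continuous on $C_i$. Indeed, let $x_l\to x$ in $C_i$. Passing
to a subsequence, we may assume that $(\Delta(x_l),\sim_{x_l})$ is a fixed pair
$(\Delta,\sim)$ with $\Delta\supset\Delta(x)$. The set where two sections of $p$
agree is open and closed in their common domain, so $\sim$ restricts to $\sim_x$.
Now $\Lambda(x_l)\to\Lambda_{\Delta,\sim}(\psi(x))$, and by Step~2 this limit has
the same $i$-th row as $\Lambda(x)$.

\smallskip\noindent
\textbf{Step 4: thresholding.}
Let $L=1+\sum_\alpha n_\alpha$. The sets
\[
 C_{i,\alpha,j}=\{x\in C_i:\lambda_{i,\alpha,j}(x)\ge1/L\}\subset U_\alpha
\]
are compact, and for fixed $i$ they cover $C_i$. Their images
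$\theta_{\alpha,j}(C_{i,\alpha,j})$ are pairwise disjoint, because a common point
$y$ would give two positive addresses in one column of $\Lambda(p(y))$. Choose
pairwise disjoint open neighborhoods of these compact images in $Y$, and let
$N_{i,\alpha,j}$ be their preimages under $\theta_{\alpha,j}$.
\end{proof}

\subsection{One step of a local homeomorphism}

A surjective local homeomorphism of a compact Hausdorff space is a covering map
with finite fibers. Choose $q\ge2$ and $\kappa\ge1$ such that each of
$\sigma_1,\dots,\sigma_k$ has at most $q$ points in every fiber and is trivial
over each member of some cover of $X$ by $\kappa$ open sets. Put
\[
 K=\kappa q^2 .
\]
For $\tau\in\{\sigma_1,\dots,\sigma_k\}$ and an open set $W$, let
\[
 \tau^{(2)}(W)=\{x\in X:|\tau^{-1}(x)\cap W|\ge2\},
\]
which is open.

\begin{lemma}[Transfer]\label{lem:transfer}
For every open set $W\subset X$ and every integer $N\ge K$,
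\begin{equation}\label{eq:transfer}
 N\cdot\tau(W)\ \oplus\ (N-K)\cdot\tau^{(2)}(W)\ \prec\ N\cdot W .
\end{equation}
\end{lemma}

\begin{proof}
Let $C\subset\tau(W)$ and $C'\subset\tau^{(2)}(W)$ be compact. Choose an open set
$W'$ with $\overline{W'}\subset W$, $C\subset\tau(W')$, and
$C'\subset\tau^{(2)}(W')$. The set $F$ of points with at least two preimages in
$\overline{W'}$ is closed, since $\tau$ is locally injective and $X$ is compact.
Put $U_0=\tau(W')\setminus F$. Each point of $U_0$ has exactly one preimage in
$W'$, and this defines a continuous section of $\tau$ over $U_0$. Moreover,
$C'\cap U_0=\varnothing$.

For each of the $\kappa$ trivializing open sets and each pair of distinct sheets
over it, take the open subset on which both sheets lie in $W$. Call these subsets
$U_1,\dots,U_D$. Then $D\le K$, and they cover $\tau^{(2)}(W)\supset F$. Hence
$U_0,\dots,U_D$ cover $C\cup C'$.

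Apply Lemma~\ref{lem:gluing} to $Y=W\times\{1,\dots,N\}$ and $p(y,l)=\tau(y)$,
with
\[
 n_0=m_0=N,\qquad n_\alpha=2N,\quad m_\alpha=2N-K\quad(1\le\alpha\le D).
\]
Condition \eqref{eq:gap} holds because $D\le K$. Take $C_i=C$ for $i\le N$ and
$C_i=C'$ for $N<i\le2N-K$. The lemma gives local sections of $\tau$ that map a
cover of these sets disjointly into the $N$ copies of $W$. Each such section
defines a bisection of $G_\sigma$.
\end{proof}

The case $N=K$ of \eqref{eq:transfer} involves no loss, so it can be iterated:
\begin{equation}\label{eq:noloss}
 K\cdot\sigma^p(W)\prec K\cdot W,\qquad p\in\N^k,\quad W\subset X\text{ open}.
\end{equation}

\section{Sufficiency in the comparison theorem}\label{sec:positive}

For a function $f$ on $X$ put $(L^pf)(x)=\sum_{\sigma^p(y)=x}f(y)$. Then
$L^{p+p'}=L^pL^{p'}$, and $L^p\one_W$ is lower semicontinuous when $W$ is open.

\subsection{Collecting the surplus}

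\begin{proposition}\label{prop:surplus}
Let $W\subset X$ be open, let $p\in\N^k$, and let $M\ge1$ be an integer. Then the
open set $O=\{L^p\one_W\ge q^M\}$ satisfies $KM\cdot O\prec2K\cdot W$.
\end{proposition}

\begin{proof}
Write $\sigma^p=\tau_n\cdots\tau_1$ with each $\tau_i$ one of the generators. Put
\[
 W_0=W,\qquad W_i=\tau_i(W_{i-1}),\qquad B_i=\tau_i^{(2)}(W_{i-1}),\qquad
 B_i^*=\tau_n\cdots\tau_{i+1}(B_i).
\]
Lemma~\ref{lem:transfer} with $N=2K$ gives
$2K\cdot W_i\oplus K\cdot B_i\prec2K\cdot W_{i-1}$. Combining these relations
with \eqref{eq:noloss}, we obtain
\begin{equation}\label{eq:collected}
 K\cdot B_1^*\oplus\dots\oplus K\cdot B_n^*\prec2K\cdot W .
\end{equation}

Fix $x\in X$, and let $F_i$ be the set of points of $W_i$ that are mapped to $x$
by $\tau_n\cdots\tau_{i+1}$. Then $|F_0|=L^p\one_W(x)$ and $|F_n|\le1$. The map
$\tau_i:F_{i-1}\to F_i$ is at most $q$-to-one, and it is injective unless
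$x\in B_i^*$. Thus a point of $O$ lies in at least $M$ of the sets $B_i^*$. The
claim follows from Lemma~\ref{lem:lists}(ii) and \eqref{eq:collected}.
\end{proof}

\subsection{Completion of the argument (proof of Theorem~\ref{thm:positive})}

Assume (c). We begin with two consequences of minimality.

Let $W$ be nonempty and open. The open sets $(\sigma^{p'})^{-1}(\sigma^p(W))$
cover $X$, and they increase when the same vector is added to $p$ and $p'$. So
there is a finite subcover with a common $p'$. Applying the surjection
$\sigma^{p'}$, we find an integer $m$ such that
\begin{equation}\label{eq:cover}
 X=\bigcup_{j\in J}\sigma^j(W),\qquad J=\{0,\dots,m\}^k .
\end{equation}

Next, apply \eqref{eq:cover} to the nonempty open set of points with at least two
preimages under a non-injective generator. By surjectivity, $L^p1$ is increasing
in $p$. Hence $L^{p_0}1\ge2$ everywhere for some $p_0$, and therefore
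\begin{equation}\label{eq:growth}
 L^{np_0}1\ge2^n,\qquad n\ge1 .
\end{equation}

Now fix a nonempty open set $W$, and let $J$ be as in \eqref{eq:cover}. Put
$M=|J|$, $\bar m=(m,\dots,m)$, and $O_p=\{L^p\one_W\ge q^M\}$. Note that
$\sigma^j(O_p)\subset O_{p+j}$. By \eqref{eq:growth} there is an $a\in\N^k$ with
$L^a1\ge Mq^M$. By \eqref{eq:cover},
\[
 \sum_{j\in J}L^{a+j}\one_W=L^a\Bigl(\sum_{j\in J}L^j\one_W\Bigr)
 \ge L^a1\ge Mq^M .
\]
So the sets $O_{a+j}$, $j\in J$, cover $X$. With $O=O_{a+\bar m}$ we get
\[
 X=\sigma^{\bar m}(X)
  =\bigcup_{j\in J}\sigma^j\bigl(\sigma^{\bar m-j}(O_{a+j})\bigr)
  \subset\bigcup_{j\in J}\sigma^j(O).
\]
Lemma~\ref{lem:lists}, relation \eqref{eq:noloss}, and
Proposition~\ref{prop:surplus} now give
\begin{equation}\label{eq:uniform}
 X\prec\bigoplus_{j\in J}K\cdot\sigma^j(O)\prec KM\cdot O\prec2K\cdot W .
\end{equation}
The constant $2K$ does not depend on $W$.

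Let $B$ be nonempty and open. Since $X$ is infinite and compact and $G_\sigma$ is
minimal, $X$ has no isolated point. Hence the orbit of any point $x$ meets $B$ in
at least $2K$ points. Bisections through the corresponding arrows show that
$2K\cdot W\prec B$ for a small open neighborhood $W$ of $x$. By
\eqref{eq:uniform}, $X\prec B$. This proves (c)$\Rightarrow$(a).

If (a) holds, an invariant measure would give measure $1$ to each of two disjoint
open sets, so (b) holds. If (c) fails, the maps define an action of $\Z^k$, which
has an invariant measure, so (b) fails. Finally, comparison follows from (a) when
(c) holds. Otherwise it follows from \cite{Nar}, which states that minimal
actions of finitely generated groups of polynomial growth on compact metrizable
spaces have comparison. \qed

\subsection{Passage to the $C^*$-algebra (proof of Corollary~\ref{cor:kirchberg})}

The following criterion will be used again in Part~B. It does not require the
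source map to be injective on $\Theta$.

\begin{lemma}\label{lem:isometry}
Let $G$ be amenable and topologically principal, with $X$ infinite. Suppose that
for every nonempty open $B\subset X$ there is an open set $\Theta\subset G$ such
that
\begin{equation}\label{eq:onesided}
 r|_\Theta\text{ is injective},\qquad r(\Theta)\subset B,\qquad s(\Theta)=X .
\end{equation}
Then $G$ is minimal, and $C^*_r(G)$ is a unital Kirchberg algebra satisfying the
UCT.
\end{lemma}

\begin{proof}
By \eqref{eq:onesided}, every orbit meets every nonempty open set. Let
$a\in C^*_r(G)$ be positive and nonzero. Since $G$ is topologically principal,
there is a nonzero positive $h\in C(X)$ that is Cuntz subequivalent to $a$
\cite{BCS}. Take $\Theta$ for $B=\{h>0\}$. By compactness of $X$, there is a
nonnegative $v\in C_c(\Theta)$ such that $\sum_{s(\eta)=x}v(\eta)^2$ is positive
for all $x$. After dividing $v$ by a function of $s(\eta)$, we may assume that
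this sum equals $1$. In the formula
\[
 (v^*v)(\gamma)=\sum_{s(\eta)=r(\gamma)}v(\eta)\,v(\eta\gamma),
\]
the arrows $\eta$ and $\eta\gamma$ have the same range. They can both lie in
$\Theta$ only if $\gamma$ is a unit. Hence $v^*v=1$.

Choose $g\in C(X)$ with $ghg=1$ on $r(\operatorname{supp}v)$ and $g\ge0$. Then
$(gv)^*h(gv)=1$, so $1$ is Cuntz subequivalent to $a$. Since $a$ was arbitrary
and $C^*_r(G)\ne\mathbb C$, the algebra is simple and purely infinite. It is
separable. Amenability implies that it is nuclear \cite{ADR} and satisfies the
UCT \cite{Tu}.
\end{proof}

If $X\prec B$, the union of the bisections in the definition satisfies
\eqref{eq:onesided}. This proves Corollary~\ref{cor:kirchberg}.

\part{Amenable groupoids without comparison}

\section{The Borsuk--Ulam obstruction}\label{sec:obstruction}

Let $M$ be a closed connected smooth manifold, and let $Z\to M$ and $Z'\to M$ be
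finite coverings. Suppose that $Z'$ has a free involution $\iota$ over $M$. Let
$\beta:Z\to Z'$ be a continuous surjection over $M$ such that
$c(z)=|\beta^{-1}(z)|$ satisfies $c(\iota z)=c(z)$. We think of the points of $Z$
as columns, grouped into blocks $\beta^{-1}\{z,\iota z\}$ of size $2c(z)$. Let
$\xi$ be the real vector bundle over $M$ with fibers
\begin{equation}\label{eq:xi}
 \xi_y=\bigl\{(f(z))_{z\in Z'_y}:\ f(z)\in\R^{2c(z)},\ f(\iota z)=-f(z)\bigr\}.
\end{equation}

\begin{lemma}\label{lem:obstruction}
Suppose that $\xi$ has a smooth section with exactly one zero, and that the
section is a local diffeomorphism there in a trivialization of $\xi$. Then there
is no finite family of continuous local sections $\theta_\nu:U_\nu\to Z$, with
pairwise disjoint images, whose open domains $U_\nu$ cover $M$.
\end{lemma}

\begin{proof}
The hypothesis says that $\xi$ has rank $\dim M$ and that its Euler number modulo
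$2$ is $1$. Hence every continuous section of $\xi$ has a zero
\cite[Chapter~5]{Hirsch}.

Suppose that $\theta_1,\dots,\theta_L$ exist, and let $(\varphi_\nu)$ be a
partition of unity with $\operatorname{supp}\varphi_\nu\subset U_\nu$. Giving the
address $\nu$ the weight $\varphi_\nu(y)$ in the column $\theta_\nu(y)$ defines a
soft configuration with one row at each $y\in M$. For $z\in Z'_y$ put
$v_\nu=(1,\nu,\dots,\nu^{2c(z)-1})$ and
\[
 f_y(z)=\sum_{\beta\theta_\nu(y)=z}\varphi_\nu(y)\,v_\nu
       -\sum_{\beta\theta_\nu(y)=\iota z}\varphi_\nu(y)\,v_\nu .
\]
In a local trivialization of $Z'$, the map $\beta\theta_\nu$ is locally constant
on $U_\nu$. So $f$ is a continuous section of $\xi$.

The points $\theta_\nu(y)$ are distinct, so at most $2c(z)$ indices occur in
$f_y(z)$. Any $2c(z)$ of the vectors $v_\nu$ are linearly independent, by the
Vandermonde determinant. Choose $\nu$ with $\varphi_\nu(y)>0$ and put
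$z=\beta\theta_\nu(y)$. Then $f_y(z)\ne0$. Thus $f$ has no zero, which is a
contradiction.
\end{proof}

The basic case is $M=(\RP^2)^t$, with $Z=Z'$ the disjoint union of the $t$ double
covers pulled back from the factors. A point of $Z_y$ is a unit vector
$a\in S^2$ over one coordinate of $y$. Send it to its first two coordinates. This
section of $\xi$ vanishes only when all these unit vectors are poles, and it is a
local diffeomorphism there. So Lemma~\ref{lem:obstruction} applies.

\section{An example with invariant measures (proof of Theorem~\ref{thm:finite})}
\label{sec:finite}

\subsection{The groupoid}

Put $a_l=2^{l+2}$, $Y_0=\RP^2$, and $Y_{l+1}=Y_l^{a_l}$. Choose points
$y_l^*\in Y_l$ such that, for every $n$, the images of the $y_l^*$ with $l\ge n$
under the iterated first coordinate projections $Y_l\to Y_n$ are dense in $Y_n$.
This is possible because the $Y_n$ are separable and the projections are onto.
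Let $f_{l,i}:Y_{l+1}\to Y_l$ be the $i$-th coordinate projection for
$1\le i\le a_l$, and let $f_{l,0}$ be the constant map with value $y_l^*$.

Let $X_n$ be the compact space of sequences $(y_n,i_n,y_{n+1},i_{n+1},\dots)$
with $y_l\in Y_l$, $0\le i_l\le a_l$, and $y_l=f_{l,i_l}(y_{l+1})$. Deleting the
first two entries is a trivial covering $X_n\to X_{n+1}$ of degree $a_n+1$. Let
$A=X_0$, let $B\to X_0$ be the pullback of $S^2\to\RP^2$ under the coordinate
$y_0$, and put $X=A\sqcup B$. We obtain finite coverings $\pi_n:X\to X_n$.

The relations $G_n=\{(x,x'):\pi_n(x)=\pi_n(x')\}$ are compact \'etale groupoids,
and $G_n$ is open in $G_{n+1}$. Their union $G$, with the inductive limit
topology, is principal and amenable \cite{ADR}. The sets of $G_n$-invariant
probability measures are nonempty, compact, and decreasing, so $G$ has an
invariant measure. Invariance under $G_0$ forces $\mu(B)=2\mu(A)$.

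To see that $G$ is minimal, note that the coordinates of a point of $X$ up to
$y_n$ form a point of a finite cover $\widetilde Y_n$ of $Y_n$. Every nonempty
open subset of $X$ contains the preimage of a nonempty open set
$O\subset\widetilde Y_n$, for some $n$. Choose $l\ge n$ such that $y_l^*$ projects
into the image of $O$ in $Y_n$. Given $x\in X$, keep $\pi_{l+1}(x)$ and set
$i_l=0$ and $i_{l-1}=\dots=i_n=1$. The new coordinate $y_n$ lies in the image of
$O$, and we choose the remaining coordinates in $O$. The resulting point is
equivalent to $x$.

\subsection{Failure of comparison}

Suppose that $A\prec B$. Since $A$ is compact, we may take finitely many
relatively compact bisections, and they all lie in some $G_n$. Put
\[
 t=\prod_{l<n}a_l,\qquad b=\prod_{l<n}(a_l+1),\qquad\text{so that}\qquad
 \frac tb\ge1-\sum_l\frac1{a_l+1}>\frac12 .
\]
Map $M=Y_n=(\RP^2)^t$ into $X_n$ by taking $i_l=1$ and
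$y_{l+1}=(y_l,\dots,y_l)$ for all $l\ge n$, and pull $\pi_n$ back to $M$.

The set $A$ pulls back to $b$ trivial sheets, indexed by $(i_0,\dots,i_{n-1})$.
The set $B$ pulls back to $b$ double covers. For the $t$ indices with no zero
entry, $y_0$ runs through the coordinates of $y_n$. These $t$ double covers form
the covering $Z$ of the basic case in Section~\ref{sec:obstruction}. The others
have $2(b-t)<b$ sheets in total.

Composing each sheet of $A$ with each bisection gives local sections of the
pullback of $B$ with pairwise disjoint images. At every point of $M$ at least $b$
of them are defined, so at least one takes its value in $Z$. Restrict each
section to the open set where it takes values in $Z$. The resulting family
contradicts Lemma~\ref{lem:obstruction}. \qed

\section{The space of legal trees}\label{sec:trees}

For Theorem~\ref{thm:main} we cannot afford even one trivial sheet beyond the
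starting point. We therefore give each double cover its own sphere. Minimality
forces some of the covers to be trivial, and we pay for these by increasing the
dimension of an earlier sphere.

\subsection{Patterns}

We shall choose integers $k_j\ge2$ for $j\ge1$. Let $S_j$ be a copy of the unit
sphere in $\R^{k_j+1}$. Its points are the \emph{letters of type $j$}, and its
\emph{poles} are the two letters whose first $k_j$ coordinates vanish. A
\emph{word} is a finite sequence of letters, and $\epsilon$ is the empty word.

\begin{definition}
A \emph{pattern} is a set $P$ of words which contains $\epsilon$, is closed under
prefixes, and has the following property. For every $w\in P$ and every $j$, the
set $\{a\in S_j:wa\in P\}$ is either empty or an antipodal pair. In the first
case $(w,j)$ is a \emph{vacancy of type $j$}. A \emph{tree} is a pattern without
vacancies.
\end{definition}

We shall also choose finite patterns $P_j$, where $P_j$ uses only letters of type
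less than $j$, and then set
\begin{equation}\label{eq:kj}
 k_j=2|P_j| .
\end{equation}
A pattern $P$ is \emph{legal} if $waP_j\subset P$ whenever $wa\in P$ and
$a\in S_j$. Each $P_j$ will itself be legal. This condition involves only
$P_1,\dots,P_{j-1}$.

To \emph{fill} a vacancy $(w,j)$ with a pair $\pm a\in S_j$ means to add the two
sets $waP_j$ and $w(-a)P_j$. Since $P_j$ is legal, filling any set of vacancies
of a legal pattern gives a legal pattern. Filling all vacancies with poles, and
repeating this countably often, extends a legal pattern $P$ to a legal tree
$P^\sharp$.

The distance between two words with the same sequence of types is the largest
Euclidean distance between corresponding letters. All other distances are $2$.
Distinct words in one pattern are at distance exactly $2$. Let $P[n]$ be the set
of words of $P$ of length at most $n$ whose letters have type at most $n$. It is
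a finite subset of a compact metric space, and we compare such sets in the
Hausdorff metric.

\subsection{Choice of the patterns}

Start with $P_1=\{\epsilon\}$ and $J_1=1$. Suppose that $P_j$ has been chosen for
$j\le J_n$, where $J_n\ge n$. Let $V_n$ be the nonempty set of legal patterns
that use only types at most $n$ and have no vacancy of these types. Choose
finitely many $t\in V_n$ whose truncations $t[n]$ are $1/n$-dense among all
truncations of members of $V_n$. For each chosen $t$, form
\[
 t[n]\ \cup\ \bigcup\{waP_i:\ wa\in t[n],\ a\in S_i\}\ \subset\ t .
\]
This is a finite legal pattern, since each $P_i$ is one. List these patterns as
$P_j$ for $J_n<j\le J_{n+1}$. They use only types at most $n<j$, as required.

Let $V$ be the set of legal trees. A sequence converges in $V$ if all its
truncations converge. The defining conditions pass to limits, because the words
of a tree stay at distance $2$ from each other. Hence $V$ is compact and
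metrizable. For a fixed sequence of $n$ types, the pairs $(t,w)$ with $w\in t$ of
these types form a covering of $V$ of degree $2^n$. The subtree
$t_w=\{u:wu\in t\}$ is legal and depends continuously on $(t,w)$.

\begin{lemma}\label{lem:dense}
Every nonempty open set $O\subset V$ contains $\{t\in V:P_j\subset t\}$ for
infinitely many $j$.
\end{lemma}

\begin{proof}
Fix $t\in O$. For all large $n$, the set $O$ contains every $t'\in V$ for which
$t'[n]$ is within $1/n$ of $t[n]$. Deleting from $t$ all words with a letter of
type greater than $n$ gives a member of $V_n$ with the same truncation. So there
is a $j\in(J_n,J_{n+1}]$ such that $P_j[n]$ is within $1/n$ of $t[n]$. If
$P_j\subset t'$, then $t'[n]=P_j[n]$, because these sets have the same
cardinality.
\end{proof}

\subsection{The test manifolds}

Fix $n\ge1$ and put $Q_0=\{\epsilon\}$. For $g=1,\dots,n$, obtain $Q_g$ from
$Q_{g-1}$ by filling all vacancies of type at most $n$ with arbitrary antipodal
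pairs. Let $M_n$ be the set of all resulting sequences $Q=(Q_1,\dots,Q_n)$. Each
round is a fiber bundle over the preceding one. Its fiber is the product of the
spaces $\RP^{k_j}$ over the vacancies $(w,j)$ being filled. Thus $M_n$ is a
closed connected manifold. Local coordinates are obtained by selecting one letter
from each chosen pair and letting these letters move independently in their
spheres.

The map $Q\mapsto Q_n^\sharp$ from $M_n$ to $V$ is continuous. A vacancy of $Q_g$
of type at most $n$ occurs at a word added in round $g$, and such a word has
length at least $g$. Consequently,
\begin{equation}\label{eq:captured}
 Q_n^\sharp[n]\subset Q_n .
\end{equation}
Let $Z_n\to M_n$ be the covering whose fiber over $Q$ is
$Q_n\setminus\{\epsilon\}$.

\begin{proposition}\label{prop:test}
There is no finite family of continuous local sections of $Z_n\to M_n$, with
pairwise disjoint images, whose open domains cover $M_n$.
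\end{proposition}

\begin{proof}
Let $Z'\to M_n$ be the covering whose fiber consists of the words $wa$, where
$(w,j)$ was filled with $\pm a$ in one of the $n$ rounds. Put $\iota(wa)=w(-a)$.
The sets $waP_j$, for $wa$ in this fiber, partition $Q_n\setminus\{\epsilon\}$.
Define $\beta(wau)=wa$ for $u\in P_j$. Then $2c(wa)=2|P_j|=k_j$ by
\eqref{eq:kj}.

The bundle \eqref{eq:xi} therefore has the section that assigns to $wa$ the first
$k_j$ coordinates of $a$. It vanishes exactly when every chosen pair is the pair
of poles, and this happens at one point of $M_n$. In the local coordinates above,
the section is the product of the projections $S_j\to\R^{k_j}$ near a pole. So it
is a local diffeomorphism, and Lemma~\ref{lem:obstruction} applies.
\end{proof}

\section{The Kirchberg example (proof of Theorem~\ref{thm:main})}\label{sec:main}

\subsection{The graph and its groupoid}

Fix an irrational number $\omega$. Define a topological graph by
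\[
 E^0=V\times\T,\qquad E^1=\bigsqcup_{j\ge1}E_j,\qquad
 E_j=\{(t,z,a):(t,z)\in E^0,\ a\in S_j\cap t\},
\]
with domain and range maps
\[
 d(t,z,a)=(t,z),\qquad \varrho(t,z,a)=(t_a,z+\omega).
\]
Each $d:E_j\to E^0$ is a double cover. A \emph{path} is a vertex, or a finite or
infinite sequence $e_1e_2\cdots$ of edges with $d(e_i)=\varrho(e_{i+1})$. Its
range is $\varrho(e_1)$, and the domain of a finite path is the domain of its
last edge. Let $E^n$ be the space of paths of length $n$, and let
$E^*=\bigsqcup_{n\ge0}E^n$.

The paths of length $n$ with domain $(t,z)$ correspond to the words $w\in t$ of
length $n$. The last letter of $w$ gives the first edge, and the range is
$(t_w,z+n\omega)$.

We use the standard path groupoid \cite{KL,Ye}. Let $X$ be the set of all paths.
For $U\subset E^*$, let $[U]$ be the set of paths with an initial segment in $U$;
the range of a path counts as its initial segment of length zero. The sets
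$[U]\setminus[C]$, with $U\subset E^*$ open and $C\subset E^*$ compact, form a
basis of a compact metrizable topology on $X$. The shift
$\sigma:X\setminus E^0\to X$, which deletes the first edge, is a local
homeomorphism defined on an open set. The groupoid
\[
 G=\{(x,p-p',y):\ p,p'\in\N,\ \sigma^p(x),\sigma^{p'}(y)
       \text{ are defined and equal}\}
\]
is second countable, Hausdorff, \'etale, and amenable \cite{Ren}. Its topology
has a basis of sets obtained by fixing $p,p'$ and restricting $x,y$ to open sets.

The shift changes the $\T$-coordinate of the range by $-\omega$. So
$\sigma^p(x)=\sigma^{p'}(x)$ forces $p=p'$, and $G$ is principal. The shift maps
$[E_1]$ onto $X$ as a double cover, so an invariant probability measure would
give $[E_1]$ measure $2$. Hence there is no such measure.

\subsection{Minimality and pure infiniteness (proof of part (a))}

We verify \eqref{eq:onesided}. Let $B\supset[U']\setminus[C]\ne\varnothing$, with
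$U'$ open and $C$ compact. For a suitable $n$, the set $U$ of paths in
$U'\cap E^n$ with no initial segment in $C$ is open and nonempty. The paths in
$C$ involve only edges of type at most $J$, for some $J$. Therefore $B$ contains
every path that begins with a member of $U$ followed by an edge of type greater
than $J$.

The open set $d(U)$ contains a nonempty open rectangle $O\times I$. Choose
integers $p_1,\dots,p_L\ge1$ such that the sets $I-p_l\omega$ cover $\T$. By
Lemma~\ref{lem:dense}, choose distinct types $j_1,\dots,j_L>J$ such that every
legal tree containing $P_{j_l}$ lies in $O$. Let $\Theta$ be the set of arrows
\[
 (\mu\eta x,\ n+p_l,\ x),\qquad 1\le l\le L,
\]
where $\mu\in U$, the path $\eta\in E^{p_l}$ has first edge of type $j_l$, and
the concatenation is defined. This set is open, and $r(\Theta)\subset B$. The
type of the $(n+1)$-st edge of $\mu\eta x$ determines $l$, and hence $x$. So $r$
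is injective on $\Theta$.

Let $x\in X$ have range $(t,z)$. Choose $l$ with $z+p_l\omega\in I$, and a word
$w\in t$ of length $p_l$ whose last letter has type $j_l$. By legality,
$P_{j_l}\subset t_w$. So the corresponding path $\eta$ has its range in
$O\times I\subset d(U)$, and $x\in s(\Theta)$. By Lemma~\ref{lem:isometry}, $G$
is minimal and $C^*_r(G)$ is a unital Kirchberg algebra satisfying the UCT.

\subsection{Finiteness of the unit space (proof of part (b))}

We first show that
\begin{equation}\label{eq:notparadoxical}
 2\cdot X\not\prec X .
\end{equation}
Otherwise there are finitely many relatively compact bisections $\Theta_\nu$,
with pairwise disjoint ranges, such that every point of $X$ lies in at least two
of their sources.

The arrows with source in the closed set $E^0$ are the triples
$(\mu,|\mu|,d(\mu))$ with $\mu\in E^*$. They form a closed subset of $G$ that is
homeomorphic to $E^*$. So each $\Theta_\nu$ defines a continuous section
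$\theta_\nu$ of $d:E^*\to E^0$ over $s(\Theta_\nu)\cap E^0$. These sections have
pairwise disjoint images. By relative compactness there is an $n$ such that all
their values are paths of length at most $n$ with edges of type at most $n$.

Pull the sections back along the map $M_n\to E^0$, $Q\mapsto(Q_n^\sharp,0)$. By
\eqref{eq:captured}, their values at $Q$ are words of $Q_n$. At each $Q$ at least
two of the sections are defined, and they give different words. So at least one
of them gives a nonempty word. Restrict each section to the open set where its
value is nonempty. We obtain local sections of $Z_n\to M_n$, with pairwise
disjoint images, whose domains cover $M_n$. This contradicts
Proposition~\ref{prop:test}, and \eqref{eq:notparadoxical} follows.

Now suppose that $X\prec B$ for an open set $B\ne X$. After shrinking, the ranges
of the bisections lie in a compact subset of $B$. Its complement $W$ is nonempty
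and open, and $X\oplus W\prec X$. By iteration, $X\oplus N\cdot W\prec X$ for
every $N$. Minimality and compactness give $X\prec N\cdot W$ for some $N$. Hence
$2\cdot X\prec X$, contrary to \eqref{eq:notparadoxical}. This proves (b).

Since $G$ has no invariant measure, comparison would give $X\prec B$ for every
nonempty open set $B$. So $G$ does not have comparison. \qed

\appendix
\section{Connectivity of soft-configuration spaces}\label{app:connectivity}

We recall the last-column argument of \cite{CKP} for
Theorem~\ref{thm:connectivity}, by induction on $n$. If $m=0$, the space is a
point. If $n=m$, choosing one address in each diagonal cell shows that it is
nonempty.

Let $n>m\ge1$. For an address $v$ in the last column, let $\cC_v$ be the
subcomplex on which all other addresses of that column have weight zero. These
subcomplexes cover $\cC_{m,n}$. Any two of them meet in the subcomplex on which
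the last column is unused. That subcomplex is a space $\cC_{m,n-1}$, which is
$(n-m-2)$-connected by induction.

Moving the mass of the row of $v$ linearly onto $v$ is a deformation retraction
of $\cC_v$ onto a space $\cC_{m-1,n-1}$. So $\cC_v$ is $(n-m-1)$-connected by
induction. The union of two $l$-connected subcomplexes with $(l-1)$-connected
intersection is $l$-connected \cite[Section~10]{Bj}. Adding the $\cC_v$ one at a
time completes the proof. \qed

\end{document}
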